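\documentclass[12pt]{article}
\title{A trichotomy for weakly o-minimal theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ba}{{\bar{a}}}
\newcommand{\bb}{{\bar{b}}}
\newcommand{\bc}{{\bar{c}}}
\newcommand{\bt}{{\bar{t}}}
\newcommand{\bw}{{\bar{w}}}
\newcommand{\bx}{{\bar{x}}}
\newcommand{\by}{{\bar{y}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
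\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\maketitle

\begin{abstract}
  Let $T$ be a weakly o-minimal theory of dense orders.  Castle and
  Hasson introduced a notion of linearity for such theories, called
  \emph{topological 1-basedness}, and found a type-definable group in
  the non-trivial linear case.  We treat the non-linear case: if $T$
  is not topologically 1-based, then any $\aleph_0$-saturated model of
  $T$ interprets the field of real numbers once a single cut is named.
  This yields a Peterzil--Starchenko trichotomy for weakly o-minimal
  theories.  We assume neither a group structure nor the exchange
  property.

  We then show that the cut is needed.  There is a weakly o-minimal
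  theory with the exchange property which is not topologically 1-based
  and interprets no infinite group.  Thus Zilber's trichotomy, in its
  literal form, fails for weakly o-minimal theories.
\end{abstract}

\section{Introduction}
Let $T$ be a complete theory expanding the theory of dense linear
orders without endpoints.  Then $T$ is \emph{weakly o-minimal}
\cite{mms} if the following holds in all of its models:
\begin{quote}
  Every definable set in one variable is a finite union of convex
  sets.
\end{quote}
Examples include o-minimal theories, real closed valued fields, and
expansions of o-minimal structures by convex sets \cite{bp}.

The trichotomy theorem of Peterzil and Starchenko \cite{ps} says that
near any point, a saturated o-minimal structure is trivial, or looks
like an ordered vector space, or expands a real closed field.  Several
things stand in the way of a weakly o-minimal version.  Algebraic
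closure need not have the exchange property.  Definable functions need
not be piecewise monotone.  Definable sets need not have suprema, and
generic differentiability can fail even in a field \cite{nodiff}.

Johnson \cite{visceral} removed the first obstacle by constructing a
dimension theory, without exchange, for all t-minimal theories.  These
include the weakly o-minimal ones.  Castle and Hasson \cite{ch} used
this dimension theory to define linearity, and they proved that
non-trivial linear structures contain type-definable groups.  The
remaining part of the trichotomy is the existence of a field in the
non-linear case.  We obtain two results about it:
\begin{enumerate}
\item A non-linear weakly o-minimal theory always yields the real
  field, provided that one may name a cut.
\item Without the cut, there need not even be a group.
\end{enumerate}

\subsection{Statement of results}
Let $\Mm$ be a monster model of a weakly o-minimal theory $T$, and let
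$M \prec \Mm$ be small.  For $a \in M^n$, the \emph{monad} $\mu(a)
\subseteq \Mm^n$ is the intersection of the open boxes around $a$ with
corners in $M$.  Let $\mu(a/\varnothing)$ be the set of realizations
of $\tp(a)$ in $\mu(a)$.
\begin{definition} \label{def-1b}
  Take $M$ sufficiently saturated.  The theory $T$ is
  \emph{topologically 1-based} if for all finite tuples $a,b$ from
  $M$, any two fibers of the projection $\mu(ab/\varnothing) \to
  \mu(b/\varnothing)$ are equal or disjoint, as subsets of
  $\mu(a/\varnothing)$.
\end{definition}
The original definition in \cite{ch} is phrased with germs of types.
It is equivalent to this one by \cite[Theorem~2]{ch}.  In the
o-minimal case it agrees with the usual notion of linearity \cite{ch}.

By a \emph{cut} we mean a downward closed subset of a model.  Our main
theorem is the following.
\begin{theorem}[see Section~\ref{sec:field}] \label{main}
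  Suppose that $T$ is weakly o-minimal and not topologically 1-based.
  Then every $\aleph_0$-saturated model $M'$ of $T$ has a cut $C$ such
  that $(M',C)$ interprets the field $(\Rr,+,\cdot)$.
\end{theorem}
Cuts are externally definable, so the Shelah expansion of $M'$
interprets $\Rr$ as well.  Combining Theorem~\ref{main} with
\cite[Theorem~1]{ch} gives the trichotomy:
\begin{corollary} \label{trichotomy}
  Let $M$ be a sufficiently saturated model of a weakly o-minimal
  theory.  Then one of the following holds.
  \begin{enumerate}
  \item $M$ is trivial in the sense of \cite{ch}.
  \item $M$ is topologically 1-based, and some open subset of $M$
    carries a type-definable, locally linear, abelian topological
    group structure.
  \item $M$ is not topologically 1-based, and the expansion of $M$ by
    some cut interprets $(\Rr,+,\cdot)$.
  \end{enumerate}
\end{corollary}
One might hope to find the field in $M$ itself, as in the o-minimal
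case.  This is impossible:
\begin{theorem}[see Section~\ref{sec:cx}] \label{cx}
  There is a weakly o-minimal theory which has the exchange property
  and is not topologically 1-based, such that none of its models
  interprets an infinite group.
\end{theorem}

The proof of Theorem~\ref{main} rests on a replacement for generic
differentiability.  Suppose that the monad of a generic point carries
a definable family of increasing bijections, with exactly one member
sending $x$ to $y$ whenever $x < y$.  We call such a family a
\emph{ruler}.  One can measure intervals by counting iterates of a
member of the family.  No group law is assumed, so there is no evident
reason for different measurements to be compatible.  We show that weak
o-minimality forces them to be compatible (Theorem~\ref{no-overtake}).
As a result, three points $x_0 \le x \le x_1$ of the monad have a
real-valued ratio, which plays the role of the standard part of
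$(x-x_0)/(x_1-x_0)$.  Definable monotone maps preserve these ratios at
generic points (Proposition~\ref{ratio-props}).  Multiplication then
appears when one varies the slope of such a map.

\subsection{Notation and conventions}
``Definable'' allows parameters.  Parameter sets are small.  Because of
the order, $\acl = \dcl$ on the home sort.  By compactness, the number
of convex components is uniformly bounded in any definable family of
subsets of $\Mm$.

A tuple is \emph{generic} over $A$ if none of its coordinates is
algebraic over $A$ together with the other coordinates.  These are the
$\acl$-independent tuples of \cite{visceral}.  Monads are always taken
over the current small model $M$.  A map defined on a monad, or on some
other convex set, is called \emph{$B$-definable} if it is the
restriction of a $B$-definable partial function.  Exponents on maps
denote iteration.

\subsection{Outline}
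Section~\ref{sec:monads} collects the basic facts about monads.
Section~\ref{sec:rulers} is the core of the paper, where we compare
rulers and construct ratios.  Section~\ref{sec:field} proves
Theorem~\ref{main}.  Section~\ref{sec:cx} proves Theorem~\ref{cx}, and
can be read after Section~\ref{sec:monads}.

\subsection{Comments on earlier work}
For non-valuational expansions of ordered groups, one can apply
\cite{ps} to an o-minimal completion \cite{wencel}.  Walsberg
\cite[Theorem~B]{walsberg} proves a dichotomy between linearity and
field structure for dp-minimal expansions of archimedean ordered
groups.  Differentiability in weakly o-minimal fields is studied in
\cite{ahhjp}.  All of these start from a group or a field.  Our proof
does not use \cite{ps}, though for o-minimal $T$ it gives a weaker
conclusion than \cite{ps} does.  The construction of ratios is modeled
on H\"older's theorem about archimedean ordered groups.

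Walsberg \cite[Theorem~A]{walsberg} found weakly o-minimal structures
which interpret no infinite field but whose Shelah expansions interpret
$\Rr$.  His examples are linear.  They show that a field in the Shelah
expansion does not imply non-linearity, and they leave open the
question answered by Theorem~\ref{cx}.

Section~\ref{sec:cx} borrows several ideas.  Johnson \cite{nodiff}
obtains a weakly o-minimal field as a dense subset of an o-minimal
structure which is closed under regular solutions of certain equations.
We do the same with a generic analytic function of the kind used by
Le~Gal \cite{legal}.  The resulting geometry is flat, and flatness
excludes groups by an argument of Hrushovski \cite{hrushovski}.  For
the connection between flatness and Hall's marriage theorem, see
\cite{evans}.

\section{Monads} \label{sec:monads}
Until the end of Section~\ref{sec:field}, $\Mm$ is a monster model of a
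weakly o-minimal theory $T$.  The order topology makes $T$ t-minimal,
so the following results apply.
\begin{fact}[{\cite[\S\S2.1--2.3]{visceral}}] \label{johnson}
  \leavevmode
  \begin{enumerate}
  \item A definable subset of $\Mm^n$ has non-empty interior iff it
    contains a product of $n$ infinite sets.  The definable sets with
    empty interior form an ideal.
  \item If $\ba$ is generic over $A$, then any $A$-definable set
    containing $\ba$ contains a neighborhood of $\ba$.  Any non-empty
    open box contains a tuple generic over $A$.
  \item If two $n$-tuples are interalgebraic over $A$, and one is
    generic over $A$, then so is the other.
  \end{enumerate}
\end{fact}
In the next two lemmas, $A \subseteq M$, and $(a,\bb) \in M^{1+n}$ is
generic over $A$.
\begin{lemma} \label{homog}
  All tuples $(x,x',\by)$ with $x < x'$ in $\mu(a)$ and $\by \in
  \mu(\bb)$ have the same type over $A$.
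\end{lemma}
\begin{proof}
  Fix a formula $\theta(x,x',\by)$ over $A$.  Call an open box $J
  \times V$ \emph{good} if $\theta$ has a constant truth value for $x <
  x'$ in $J$ and $\by \in V$.  We must show that $(a,\bb)$ lies in a
  good box.  The union of the good boxes is $A$-definable.  If it omits
  $(a,\bb)$, then it is disjoint from some box $J \times V$.

  For each $(x,\by)$, the truth value of $\theta(x,x',\by)$ is constant
  for $x'$ slightly greater than $x$.  Shrinking the box and possibly
  negating $\theta$, we may assume that this value is always ``true''.
  Let $G \subseteq V$ be a product of $n$ countably infinite sets.  By
  saturation, choose points
  \[
  x_1 < x_2 < \cdots < z < \cdots < z_2 < z_1
  \]
  in $J$ such that $\theta(x_i,x',\by)$ holds for $x' \in (x_i,z_i]$
  and $\by \in G$.  The definable set
  \[
  \{(x,\by) \in J \times V : x < z \text{ and } \theta(x,x',\by)
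  \text{ for all } x' \in (x,z]\}
  \]
  contains $\{x_1,x_2,\ldots\} \times G$.  So it contains a box, and
  this box is good, a contradiction.
\end{proof}
\begin{lemma} \label{implicit}
  Let $f$ be an $A$-definable function defined at $(a,\bb)$, with value
  $c \in M$.
  \begin{enumerate}
  \item $f$ is continuous at $(a,\bb)$.  Hence it maps $\mu(a) \times
    \mu(\bb)$ into $\mu(c)$.
  \item Either the maps $f(-,\by)$ for $\by \in \mu(\bb)$ are all
    constant on $\mu(a)$, or they are all strictly monotone bijections
    $\mu(a) \to \mu(c)$, in the same direction.  In the second case
    $(c,\bb)$ is generic over $A$, and the inverse maps are given by an
    $A$-definable function of $(z,\by)$.
  \end{enumerate}
\end{lemma}
In the first case of (2), we say that $f$ \emph{ignores} its first
variable.
\begin{proof}
  By Lemma~\ref{homog}, $f$ is constant or strictly monotone in each
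  variable on a box around $(a,\bb)$, in a fixed direction.

  (1) A strictly monotone definable function on an interval has only
  finitely many discontinuities, because its image is a finite union of
  convex sets.  So $f$ is continuous in each variable separately at the
  generic point $(a,\bb)$, and therefore on a neighborhood of it.  A
  function which is monotone and continuous in each variable is
  continuous.

  (2) In the strictly monotone case, $a$ is an isolated solution of
  $f(x,\bb) = c$.  Thus $a = g(c,\bb)$ for some $A$-definable $g$, and
  $(c,\bb)$ is generic by Fact~\ref{johnson}(3).  The identities
  $g(f(x,\by),\by) = x$ and $f(g(z,\by),\by) = z$ hold at these generic
  points, hence on their monads.  Now apply (1) to $f$ and $g$.
\end{proof}

\section{Rulers and ratios} \label{sec:rulers}
\subsection{Rulers}
Let $U \subseteq \Mm$ be a non-empty convex set without endpoints, not
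necessarily definable.  Say that $U$ is \emph{homogeneous over $B$} if
all pairs $x < y$ from $U$ have the same type over $B$.  In the
situation of Lemma~\ref{homog}, $\mu(a)$ is homogeneous over $A\by$ for
every $\by \in \mu(\bb)$.
\begin{definition}
  Let $U$ be homogeneous over $B$.  A \emph{ruler} on $U$ over $B$ is a
  set $\cR$ of increasing bijections $U \to U$, called \emph{steps},
  with these properties:
  \begin{enumerate}
  \item $u(x) > x$ for all $u \in \cR$ and $x \in U$.
  \item If $u,v \in \cR$ are distinct, then $u < v$ everywhere or $u >
    v$ everywhere.
  \item For $x < y$ in $U$ there is a step $u_{x,y}$ sending $x$ to
    $y$, and the map $(x,y,z) \mapsto u_{x,y}(z)$ is $B$-definable.
  \end{enumerate}
\end{definition}
The step $u_{x,y}$ is unique by (2).  We call it the step
\emph{through} $(x,y)$.
\begin{lemma} \label{ruler-exists}
  Let $(a,e) \in M^2$ be generic over $A \subseteq M$.  Suppose that
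  some $A$-definable function $h$ is strictly monotone in both
  variables near $(a,e)$.  Then $\mu(a)$ has a ruler over $Ae$.
\end{lemma}
\begin{proof}
  For $w \in \mu(e)$, let $u_w = h(-,e)^{-1} \circ h(-,w)$.  By
  Lemma~\ref{implicit}, $u_w$ is an increasing bijection of $\mu(a)$.
  For each $x \in \mu(a)$, the map $w \mapsto u_w(x)$ is a strictly
  monotone bijection $\mu(e) \to \mu(a)$ sending $e$ to $x$.  Its
  direction does not depend on $x$, and its inverse is uniformly
  $Ae$-definable.  So the $u_w$ with $w$ on the appropriate side of $e$
  form a ruler.
\end{proof}
\begin{remark} \label{ruler-rem}
  Let $U$ be homogeneous over $B$, and consider rulers over $B$.
  \begin{enumerate}
  \item Inverses of steps are uniformly $B$-definable.  Indeed, by
    convexity $u_{x,y}^{-1}(z)$ is the greatest $w < z$ which the
    defining function sends to $z$.
  \item Starting from a pair $x < y$, construct finitely many points by
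    forming steps and applying them or their inverses.  These points
    are $B$-definable functions of $(x,y)$.  So their order type does
    not depend on $(x,y)$.  This is what ``by homogeneity'' will mean.
  \item If $\cR$ is a ruler and $p \ge 1$, then $\cR^p = \{u^p : u \in
    \cR\}$ is a ruler.  The only issue is to find, given $x < z$, some
    $y \in (x,z]$ with $u_{x,y}^p(x) = z$.  Such a $y$ exists for at
    least one pair $x < z$, hence for all pairs, and it is unique.
  \item If we reverse the order on $\Mm$ and invert all steps, rulers
    remain rulers.  We call the resulting version of a statement its
    \emph{mirror image}.
  \end{enumerate}
\end{remark}

\subsection{Comparing two rulers}
Fix $U$ homogeneous over $B$.  All rulers in this subsection are on $U$
and over $B$.
\begin{definition}
  Let $\cR$ and $\cS$ be rulers.  Take $t \in \cR$, $u \in \cS$, and $y
  \in U$ with $u(y) = t(y)$.
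  \begin{itemize}
  \item $\cS$ \emph{overtakes $\cR$ on the left} if $u^{-k}(y) \le
    t^{-k-1}(y)$ for some $k \ge 1$.
  \item $\cS$ \emph{overtakes $\cR$ on the right} if $u^{k}(y) \ge
    t^{k+1}(y)$ for some $k \ge 1$.
  \end{itemize}
\end{definition}
By homogeneity, these conditions and their witnesses $k$ do not depend
on $t,u,y$.  The two conditions are mirror images of each other, up to
shifting $k$ by one.
\begin{theorem} \label{no-overtake}
  No ruler overtakes another.  Equivalently, if $t$ and $u$ are steps
  of any two rulers and $u(y) = t(y)$, then
  \[
  t^{n-1}(y) < u^n(y) < t^{n+1}(y) \quad \text{for all } n \in \Zz.
  \]
\end{theorem}
The proof needs three lemmas.  The first is the only point in this
section where weak o-minimality is used directly.  It says that a
definable map cannot everywhere double back by more than its own
displacement.
\begin{lemma} \label{nesting}
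  Let $\phi : U \to U$ be definable, with $\phi(y) < y$ for all $y$.
  Let $\tau$ be a bijection of $U$ with $\tau(y) > y$ for all $y$.
  Then $\phi(\tau(y)) \ge \phi(\phi(y))$ for some $y \in U$.
\end{lemma}
\begin{proof}
  Suppose not.  Choose any $y_0 \in U$, and put $y_{n+1} =
  \tau^{-1}(\phi(y_n))$ and $y'_n = \tau(y_n)$.  Then $y'_{n+1} =
  \phi(y_n) < y_n$, so
  \[
  y'_0 > y_0 > y'_1 > y_1 > \cdots.
  \]
  We have $\phi(y'_n) < \phi(\phi(y_n)) = \phi(y'_{n+1})$, so the
  values $\phi(y'_n)$ increase.  The values $\phi(y_n) = y'_{n+1}$
  decrease.  Also $\phi(y'_n) < \phi(\phi(y_n)) < \phi(y_n)$.
  Therefore, for any $m$ and $c = \phi(y_m)$,
  \[
  \phi(y'_n) < c \le \phi(y_n) \quad \text{for all } n \le m.
  \]
  The set $\{y : \phi(y) < c\}$ then has more than $m$ convex
  components.  This contradicts the uniform bound on the number of
  components.
\end{proof}
\begin{lemma} \label{one-side}
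  Suppose that $\cS$ overtakes $\cR$ on the left, with witness $k$.
  Fix $t \in \cR$, and let $u_y \in \cS$ be the step through
  $(y,t(y))$.  Then for all $y \in U$ and $n \ge 0$,
  \[
  u_y^n(y) \le t^n(y), \qquad u_y^{-n}(y) \le t^{-n}(y), \qquad
  u_y^{-kn}(y) \le t^{-(k+1)n}(y).
  \]
  In particular, $\cS$ does not overtake $\cR$ on the right.
\end{lemma}
\begin{proof}
  By homogeneity, the comparison between $u_{t(y)}$ and $u_y$ does not
  depend on $y$.  If $u_{t(y)} \le u_y$ always, then $u_y(z) \le t(z)$
  at each point $z = t^{-j}(y)$ with $j \ge 0$.  This gives
  $u_y^{-k}(y) \ge t^{-k}(y)$, contrary to the choice of $k$.  So the
  steps $u_z$ increase along each $t$-orbit.

  For $z = t^j(y)$ with $j \ge 0$, we get $u_y(z) \le u_z(z) = t(z)$.
  For $z = t^{-j}(y)$ with $j \ge 0$, we get $u_y^{-1}(z) \le
  t^{-1}(z)$ and $u_y^{-k}(z) \le u_z^{-k}(z) \le t^{-k-1}(z)$.  The
  three inequalities follow by induction on $n$.
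\end{proof}
The next lemma turns a discrepancy between two rulers into a
discrepancy, on the opposite side, between two powers of one ruler.
\begin{lemma} \label{key}
  Suppose that $\cS$ overtakes $\cR$ on the left, with witness $k$.
  Let $p < q$ be positive integers with $kq < (k+1)p$.  Then $\cS^p$
  overtakes $\cS^q$ on the right.
\end{lemma}
\begin{proof}
  Assume that it does not.
  \begin{claim} \label{persist}
    Let $a,b \in \cS$ and $y \in U$.  If $b^{pm}(y) \ge a^{q(m+1)}(y)$
    for some $m \ge 1$, then $b^{-pn}(y) \le a^{-qn}(y)$ for all $n \ge
    0$.
  \end{claim}
  \begin{proof}[Proof of the claim]
    Put $y_j = a^{qj}(y)$.  It is enough to show that $b^p(y_j) >
    y_{j+1}$ for all $j \le 0$.  Otherwise, take the greatest $j \le 0$
    with $b^p(y_j) \le y_{j+1}$.  Let $c \in \cS^p$ be the step through
    $(y_j,y_{j+1})$.  Then $c \ge b^p$, so $c(y_i) \ge y_{i+1}$ for $j
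    \le i \le 0$.  Hence
    \[
    c^{m-j}(y_j) \ge c^m(y_0) \ge b^{pm}(y_0) \ge y_{m+1} =
    (a^q)^{m-j+1}(y_j).
    \]
    So $\cS^p$ overtakes $\cS^q$ on the right, contrary to our
    assumption.
  \end{proof}
  Fix $t \in \cR$, let $u_y$ be as in Lemma~\ref{one-side}, and put
  \[
  \phi_n(y) = u_y^{-n}(y), \qquad D = kpq, \qquad L = (k+1)pq.
  \]
  Note that $\phi_n(y)$ strictly decreases with $n$.  Given $y$, let
  $y' = t^L(y)$, $a = u_y$, and $b = u_{y'}$.  Lemma~\ref{one-side}
  gives $b^{-D}(y') \le y$ and $a^L(y) \le y'$, so $b^D(y) \ge a^L(y)$.
  For $m = kq$ we have $pm = D$ and $q(m+1) \le L$.  Thus
  Claim~\ref{persist} applies, and
  \begin{equation} \label{gain}
    \phi_{pn+D}(t^L(y)) = b^{-pn}(b^{-D}(y')) \le b^{-pn}(y) \le
    \phi_{qn}(y)
  \end{equation}
  for all $n \ge 0$ and $y \in U$.

  Choose a real number $\rho$ with $1 < \rho < q/p$.  By (\ref{gain}),
  for each sufficiently large $K$ there is $K' \ge \rho K$ with
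  $\phi_K(t^L(y)) \le \phi_{K'}(y)$ for all $y$.  Iterate this $i$
  times, where $\rho^i > 2$, and put $\tau = t^{iL}$.  For a large
  fixed $K$ we obtain
  \begin{equation} \label{double}
    \phi_K(\tau(y)) < \phi_{2K}(y) \quad \text{for all } y \in U.
  \end{equation}

  Let $z = \phi_K(y)$.  We claim that $u_z \le u_y$.  If not, then by
  Lemma~\ref{one-side},
  \[
  y = u_y^K(z) < u_z^K(z) \le t^K(z),
  \]
  whereas the same lemma gives $z = u_y^{-K}(y) \le t^{-K}(y)$.  This
  proves the claim.  Consequently,
  \[
  \phi_K(\phi_K(y)) = u_z^{-K}(z) \ge u_y^{-K}(z) = \phi_{2K}(y) >
  \phi_K(\tau(y))
  \]
  for all $y$, using (\ref{double}).  This contradicts
  Lemma~\ref{nesting}.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{no-overtake}]
  Passing to the mirror image if necessary, suppose that $\cS$
  overtakes $\cR$ on the left, with witness $k$.  Let $p = k+1$.  By
  Lemma~\ref{key}, $\cS^p$ overtakes $\cS^{p+1}$ on the right.  Apply
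  the mirror image of Lemma~\ref{key} to this pair of rulers.  It shows
  that $\cS^{pn}$ overtakes $\cS^{p(n+1)}$ on the left for all large
  $n$.  But for $n > k$, Lemma~\ref{key} says that $\cS^{pn}$ overtakes
  $\cS^{p(n+1)}$ on the right.  This contradicts Lemma~\ref{one-side}.
\end{proof}
\begin{corollary} \label{rigid}
  Let $b$ and $c$ be steps of any two rulers.  Suppose that $c^q(y) \le
  b(y) < c^{q+1}(y)$.  Then $c^{q-1}(z) < b(z) < c^{q+2}(z)$ for all
  $z$ in the $c$-orbit of $y$.
\end{corollary}
\begin{proof}
  It suffices to prove the following for $m \ge 1$: if $b(y) \le
  c^m(y)$, then $b(z) < c^{m+1}(z)$ on the $c$-orbit of $y$.  The upper
  bound is the case $m = q+1$.  The lower bound is trivial for $q \le
  1$, and otherwise follows by taking $m = q-1$ and exchanging $y$ with
  $z$.

  Let $\cS$ be the ruler containing $b$.  Increasing $b$ within $\cS$,
  we may assume $b(y) = c^m(y)$.  By Theorem~\ref{no-overtake},
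  $c^{m(n-1)}(y) < b^n(y) < c^{m(n+1)}(y)$ for all $n \in \Zz$.  In
  particular, $z$ lies between two points of the $b$-orbit of $y$.  So
  there is a constant $D$ such that
  \begin{equation} \label{rate}
    c^{mn-D}(z) < b^n(z) < c^{mn+D}(z) \quad \text{for all } n \in \Zz.
  \end{equation}
  Let $b_j \in \cS$ be the step through $(c^j(z),c^{j+m+1}(z))$.  By
  homogeneity, the sequence $(b_j)_{j \in \Zz}$ is weakly monotone.
  Suppose that $b \ge b_0$.  Then $b \ge b_j$ for all $j \ge 0$, or for
  all $j \le 0$.  Accordingly, either $b^n(z) \ge c^{(m+1)n}(z)$ for
  all $n \ge 0$, or $b^{-n}(z) \le c^{-(m+1)n}(z)$ for all $n \ge 0$.
  Both contradict (\ref{rate}).  Thus $b < b_0$, as required.
\end{proof}

\subsection{Ratios}
Suppose that $U$ is homogeneous over $B$ and has at least one ruler
over $B$.  For a step $b$ and points $x \le x'$, let
\[
\#_b(x,x') = \#_b(x',x) = \sup \{n : b^n(x) \le x'\}.
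\]
If $x'$ is between $x$ and $x''$, then
\begin{equation} \label{additive}
  \#_b(x,x') + \#_b(x',x'') \le \#_b(x,x'') \le \#_b(x,x') +
  \#_b(x',x'') + 1.
\end{equation}
Let $x_0 \ne x_1$.  A sequence $(b_n)$ of steps of rulers over $B$ is
\emph{fine} for $x_0,x_1$ if the numbers $\#_{b_n}(x_0,x_1)$ are finite
and tend to infinity.  Fine sequences exist: when $x_0 < x_1$,
Remark~\ref{ruler-rem}(3) provides steps with $b_n^n(x_0) = x_1$.
Below, ``between'' includes the endpoints.
\begin{proposition} \label{ratio-exists}
  If $x$ is between $x_0$ and $x_1$, then the limit
  \[
  r(x_0,x,x_1) = \lim_{n \to \infty}
  \frac{\#_{b_n}(x_0,x)}{\#_{b_n}(x_0,x_1)} \in [0,1]
  \]
  exists, and is the same for all fine sequences $(b_n)$.
\end{proposition}
\begin{proof}
  By (\ref{additive}) we may assume $x_0 < x_1$.  Let $(c_n)$ be fine.
  Let $b$ be any step such that $m' = \#_b(x_0,x_1)$ is finite and
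  positive, and put $m = \#_b(x_0,x)$.  The numbers $q_n =
  \#_{c_n}(x_0,b(x_0))$ are finite, because $b(x_0) \le x_1$.  For $w
  \in [x_0,x_1]$, Corollary~\ref{rigid} gives
  \[
  (q_n - 1)\,\#_b(x_0,w) \le \#_{c_n}(x_0,w) \le
  (q_n+2)(\#_b(x_0,w)+1).
  \]
  Taking $w = x_1$ shows that $q_n \to \infty$.  So every limit point
  of $\#_{c_n}(x_0,x)/\#_{c_n}(x_0,x_1)$ lies in the interval
  \[
  \left[\frac{m}{m'+1},\ \frac{m+1}{m'}\right].
  \]
  This interval does not depend on $(c_n)$, and has length at most
  $2/m'$.  As $m'$ can be arbitrarily large, the result follows.
\end{proof}
We call $r(x_0,x,x_1)$ a \emph{ratio}.  Ratios are unchanged if we
reverse the order, or if we enlarge $B$ while keeping $U$ homogeneous.
\begin{proposition} \label{ratio-props}
  Ratios have the following properties.
  \begin{enumerate}
  \item \label{r-type} For triples from $U$, the ratio depends only on
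    the type over $B$.
  \item \label{r-map} Let $U'$ also be homogeneous over $B$, with a
    ruler over $B$.  Let $\psi : U \to U'$ be a monotone bijection,
    with $\psi$ and $\psi^{-1}$ both $B$-definable.  Then $\psi$
    preserves ratios.
  \item \label{r-sym} $r(x_0,x,x_1) + r(x_1,x,x_0) = 1$.
  \item \label{r-mult} If $v \ne x_0$ is between $x_0$ and $x_1$, and
    $w$ is between $x_0$ and $v$, then
    \[
    r(x_0,w,x_1) = r(x_0,w,v) \cdot r(x_0,v,x_1).
    \]
  \item \label{r-add} If $b$ is a step and $x_0 \le x < b(x) \le x_1$,
    then
    \[
    r(x_0,b(x),x_1) = r(x_0,x,x_1) + r(x_0,b(x_0),x_1).
    \]
  \item \label{r-onto} If $x_0 < x_1$, then $r(x_0,-,x_1)$ is weakly
    increasing.  It takes each rational value in $[0,1]$ at a point of
    $\dcl(Bx_0x_1)$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  For (\ref{r-type}), compute the ratio using the $n$th roots of the
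  step joining $x_0$ and $x_1$ in one fixed ruler.  For (\ref{r-map}),
  conjugate a ruler on $U'$ by $\psi$, inverting the steps if $\psi$ is
  decreasing.  The result is a ruler on $U$ over $B$ with the same
  counts, so Proposition~\ref{ratio-exists} applies.  Part
  (\ref{r-sym}) follows from (\ref{additive}).

  In (\ref{r-mult}), both sides vanish if $r(x_0,v,x_1) = 0$.
  Otherwise, a fine sequence for $x_0,x_1$ is also fine for $x_0,v$,
  and the formula is clear.

  For (\ref{r-add}), let $c$ be a member of a fine sequence, and put $j
  = \#_c(x_0,x)$ and $q = \#_c(x_0,b(x_0))$.  By Corollary~\ref{rigid},
  $c^{j+q-1}(x_0) < b(x) < c^{j+q+3}(x_0)$.  Now divide by
  $\#_c(x_0,x_1)$ and pass to the limit.

  In (\ref{r-onto}), monotonicity is clear.  If $b^n(x_0) = x_1$, then
  (\ref{r-add}) gives $r(x_0,b^j(x_0),x_1) = j/n$ for $0 \le j \le n$.
\end{proof}

\section{The field} \label{sec:field}
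In this section, assume that $T$ is not topologically 1-based.

\subsection{A family of curves}
We first extract a family of plane curves $y = f(x,s,t)$.  For fixed
$t$, there will be exactly one curve through each point $(x,y)$, and
its label will be $s = g(x,y,t)$.
\begin{lemma} \label{curves}
  For a suitable small model $M$, there are a finite set $A \subseteq
  M$, two $A$-definable functions $f$ and $g$, and elements $x_0$,
  $y_0$, and $t_i$ \textup{(}$i \in \Qq$\textup{)} of $M$ with the
  following properties.  Write $s_i = g(x_0,y_0,t_i)$.
  \begin{enumerate}
  \item The tuple formed by $x_0$, $y_0$, and the $t_i$ is generic over
    $A$.  The sequence $(t_i)$ is indiscernible over $Ax_0y_0$.
  \item For $x \in \mu(x_0)$, the map $g(x,-,t_i)$ is a monotone
    bijection $\mu(y_0) \to \mu(s_i)$, with inverse $f(x,-,t_i)$.
  \item If $x \in \mu(x_0)$ and $x > x_0$, then the values
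    $f(x,s_i,t_i)$ are pairwise distinct.
  \item Each of $\mu(x_0)$, $\mu(y_0)$, and $\mu(s_i)$ has a ruler over
    $A$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  \emph{Step 1: reduction to one function.}  Take $a,b$ violating
  Definition~\ref{def-1b}.  Let $\ba$ be a minimal subtuple of $a$ with
  $a \in \dcl(\ba b)$.  Let $\bb$ be a minimal subtuple of $b$ with $b
  \in \dcl(\ba\bb)$.  Then $\ba$ is generic over $b$ and $\bb$ is
  generic over $\ba$, so $(\ba,\bb)$ is generic over $\varnothing$.

  Write $a = F(\ba,\bb)$ and $b = G(\ba,\bb)$ with $F,G$ 0-definable,
  using coordinate projections for the entries $\ba$ of $a$ and $\bb$
  of $b$.  By Lemma~\ref{implicit}, $\mu(ab/\varnothing)$ is the image
  of $\mu(\ba) \times \mu(\bb)$ under $(F,G)$.  Since $\ba$ is generic
  over $b$, the function $G(-,\bb)$ is constant near $\ba$, and so
  $G(\bx,\by)$ ignores all the variables $\bx$.  Hence the fibers in
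  Definition~\ref{def-1b} are the sets $F(\mu(\ba),\by)$ for $\by \in
  \mu(\bb)$.

  Two of these fibers meet without being equal.  Replacing $F$ with one
  of its coordinates, we find $\by,\by' \in \mu(\bb)$ such that
  \begin{equation} \label{nonlinear}
    F(\bx,\by) = F(\bx,\by') \text{ for some, but not all, } \bx \in
    \mu(\ba).
  \end{equation}

  \emph{Step 2: reduction to three variables.}  By (\ref{nonlinear}),
  $F$ does not ignore all of $\by$.  Write $\by = (s,\bt)$, where $F$
  is strictly monotone in $s$.  Let $Y$ be the monad of $F(\ba,\bb)$.
  By Lemma~\ref{implicit}, we have bijections
  \[
  P^{\bt}_{\bx,\bx'} = F(\bx',-,\bt) \circ F(\bx,-,\bt)^{-1} : Y \to Y.
  \]
  If these were all independent of $\bt$, then (\ref{nonlinear}) would
  be impossible.  They compose in the obvious way, so we can change one
  coordinate at a time.  We find coordinates $x$ of $\bx$ and $t$ of
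  $\bt$ such that $P^{\bt}_{\bx,\bx'}$ depends on $t$, for some
  $\bx,\bx'$ differing only in $x$.

  Let $\bw$ list the remaining coordinates of $\bx$ and $\bt$.  Let
  $X,I,W$ be the monads over which $x,t,\bw$ range.  Write $F$ as
  $f(x,s,t,\bw)$, let $g(x,y,t,\bw)$ be its inverse in $s$, and put
  \[
  p(x,x',y,t,\bw) = f(x',g(x,y,t,\bw),t,\bw).
  \]
  Then $p$ depends on $t \in I$ for some $x < x'$ in $X$, some $y \in
  Y$, and some $\bw \in W$.  In particular, neither $f$ nor $g$ ignores
  $x$, so both are strictly monotone in $x$.

  Let $Z$ be the union of all open boxes $X' \times Y' \times I' \times
  W'$ such that $p$ is defined and independent of $t \in I'$ whenever
  $x < x'$ lie in $X'$, $y \in Y'$, and $\bw \in W'$.  The set $Z$ is
  0-definable.  It omits the generic point at the center of $X \times Y
  \times I \times W$, so it is disjoint from that whole monad.

  \emph{Step 3: choice of points.}  Monads contain open boxes, and
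  genericity is a type-definable condition.  By
  Fact~\ref{johnson}(2), compactness, and Ramsey's theorem, choose
  \[
  x_0,x_* \in X, \qquad y_0,y_* \in Y, \qquad \bw_0 \in W, \qquad t_*,
  t_i \in I \quad (i \in \Qq)
  \]
  so that the whole tuple is generic over $\varnothing$, and $(t_i)$ is
  indiscernible over the other entries.  Enlarge $M$ to contain these
  elements.  From now on $\mu(-)$ refers to the enlarged model.  The
  new monads are contained in the old ones.

  Let $A = \{x_*,y_*,t_*\} \cup \bw_0$, and substitute $\bw_0$ for
  $\bw$ in $f$ and $g$.  Part (1) is clear, and (2) follows from
  Lemma~\ref{implicit}.  For (4), apply Lemma~\ref{ruler-exists} to
  $g(-,-,t_*)$ at $(x_0,y_*)$ and at $(x_*,y_0)$, and to $f(-,-,t_*)$
  at $(x_*,s_i)$.  The last pair is generic over $t_*\bw_0$ by
  Fact~\ref{johnson}(3), since $s_i$ and $y_0$ are interdefinable over
  $x_0t_i\bw_0$.

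  Suppose that (3) fails.  By Lemma~\ref{homog} and indiscernibility,
  the values $f(x,s_i,t_i)$ then all agree for $x$ slightly greater
  than $x_0$.  Fix $x_1 > x_0$ in $\mu(x_0)$.  The function $t \mapsto
  p(x_0,x_1,y_0,t,\bw_0)$ takes the same value at all $t_i$.  By weak
  o-minimality, it is constant on the interval between $t_i$ and $t_j$
  for some $i < j$.  Now $(x_0,y_0,\bw_0)$ is generic over $t_it_j$.
  By Lemma~\ref{homog}, $t \mapsto p(x,x',y,t,\bw)$ is constant on that
  interval for all $x < x'$ near $x_0$ and all $(y,\bw)$ near
  $(y_0,\bw_0)$.  So $(x_0,y_0,t_l,\bw_0) \in Z$ for $i < l < j$, which
  is a contradiction.
\end{proof}

\subsection{Multiplication}
Fix the data of Lemma~\ref{curves}.  Ratios in $\mu(x_0)$, $\mu(y_0)$,
and $\mu(s_0)$ are computed with rulers over $A$.  Fix $x_1 > x_0$ in
$\mu(x_0)$, and let $A_1 = Ax_0y_0x_1$.  A formula over $M$ holds of
$x_1$ iff it holds immediately to the right of $x_0$.  Therefore
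$(t_i)$ is indiscernible over $A_1$.

Define
\[
\beta(x,t) = g\bigl(x,\ f(x,g(x_0,y_0,t),t),\ t_0\bigr).
\]
In words, follow the $t$-curve from $(x_0,y_0)$ to the abscissa $x$,
and record the label of the $t_0$-curve through the resulting point.
For the family of lines $y = s + tx$ in an ordered field, $\beta(x,t) =
s_0 + (t-t_0)(x-x_0)$.  We will recover this formula at the level of
ratios.  Put
\[
z_i = f(x_1,s_i,t_i) \in \mu(y_0), \qquad v_i = \beta(x_1,t_i) =
g(x_1,z_i,t_0) \in \mu(s_0).
\]
The $z_i$ are distinct and indiscernible over $A_1$.  So the sequences
$(z_i)$ and $(v_i)$ are strictly monotone.  Note that $v_0 = s_0$.
\begin{lemma} \label{affine}
  For $j \ne 0$, the map $\beta(-,t_j)$ is a ratio-preserving monotone
  bijection $\mu(x_0) \to \mu(s_0)$, sending $x_0$ to $s_0$ and $x_1$
  to $v_j$.
\end{lemma}
\begin{proof}
  The map is $x \mapsto g(x,f(x,s_j,t_j),t_0)$, so it is definable over
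  $B = As_jt_jt_0$.  The tuple $(x_0,s_j,t_j,t_0)$ is interdefinable
  over $A$ with $(x_0,y_0,t_j,t_0)$.  Hence $x_0$ is generic over $B$.
  The map is not constant, as $v_j \ne s_0$.  By Lemma~\ref{implicit},
  it is a monotone bijection with $B$-definable inverse, and $s_0$ is
  generic over $B$.  Both monads are therefore homogeneous over $B$,
  and Proposition~\ref{ratio-props}(\ref{r-map}) applies.
\end{proof}
\begin{lemma} \label{spread}
  After possibly replacing the index $i$ by $-i$, we have
  $r(s_0,v_1,v_2) < 1$.
\end{lemma}
\begin{proof}
  By indiscernibility and
  Proposition~\ref{ratio-props}(\ref{r-type},\ref{r-sym}),
  \[
  r(z_0,z_1,z_2) + r(z_0,z_{-1},z_{-2}) = r(z_0,z_1,z_2) +
  r(z_2,z_1,z_0) = 1.
  \]
  So we may assume $r(z_0,z_1,z_2) < 1$.  The tuples $(y_0,x_0,t_0)$
  and $(s_0,x_0,t_0)$ are generic over $A$.  By Lemma~\ref{homog},
  $\mu(y_0)$ and $\mu(s_0)$ are homogeneous over $Ax_1t_0$.  Hence
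  $g(x_1,-,t_0)$ preserves ratios, and it sends $z_i$ to $v_i$.
\end{proof}
Let $J$ be the closed interval with endpoints $t_{1/2}$ and $t_3$.
\begin{lemma} \label{fill}
  Every $t \in J$ has the same type as $t_1$ over $A_1t_0$.  Every $v$
  between $v_1$ and $v_2$ equals $\beta(x_1,t)$ for some $t \in J$.
\end{lemma}
\begin{proof}
  Suppose that a $B$-definable set contains all terms of an infinite
  $B$-indiscernible sequence of elements.  Then it contains the convex
  hull of the sequence.  Otherwise, by indiscernibility, it would omit
  a point between any two terms, contradicting weak o-minimality.

  For the first statement, apply this to $(t_i)_{i > 0}$ over $A_1t_0$.
  For the second, apply it to the sequence $(v_i)_{1/2 < i < 3}$ and
  the set $\beta(x_1,J)$, over $A_1t_0t_{1/2}t_3$.
\end{proof}
The order direction plays no role in what we have proved, so assume
$s_0 < v_2$.  Put
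\[
D = [s_0,v_2], \qquad \st(u) = r(s_0,u,v_2) \text{ for } u \in D,
\qquad \lambda = \st(v_1) < 1.
\]
\begin{proposition} \label{product}
  There is a definable relation $P \subseteq D \times [v_1,v_2] \times
  D$ such that
  \begin{enumerate}
  \item for all $u \in D$ and $v \in [v_1,v_2]$, some $w$ satisfies
    $P(u,v,w)$;
  \item $P(u,v,w)$ implies $\st(w) = \st(u)\st(v)$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $x$ be between $x_0$ and $x_1$.  Let $t \in J$ be such that $v =
  \beta(x_1,t)$ lies in $[v_1,v_2]$.  By Lemma~\ref{fill}, some
  automorphism $\sigma$ over $A_1t_0$ sends $t_1$ to $t$.  Put $x' =
  \sigma^{-1}(x)$, which is also between $x_0$ and $x_1$.  Then
  $\sigma$ sends the triple $(s_0,\beta(x',t_1),v_1)$ to
  $(s_0,\beta(x,t),v)$.  In particular $\beta(x,t)$ is between $s_0$
  and $v$, so both triples lie in $\mu(s_0)$.  By
  Proposition~\ref{ratio-props}(\ref{r-type}) and Lemma~\ref{affine},
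  \[
  r(s_0,\beta(x,t),v) = r(s_0,\beta(x',t_1),v_1) = r(x_0,x',x_1) =
  r(x_0,x,x_1).
  \]
  Lemma~\ref{affine} also gives $r(x_0,x,x_1) = \st(\beta(x,t_2))$.
  Thus, by Proposition~\ref{ratio-props}(\ref{r-mult}),
  \[
  \st(\beta(x,t)) = \st(\beta(x,t_2)) \cdot \st(\beta(x_1,t)).
  \]
  Let $P$ be the set of triples $(\beta(x,t_2),\beta(x_1,t),
  \beta(x,t))$ with $x,t$ as above.  We have just proved (2).  Part (1)
  follows from Lemmas~\ref{affine} and \ref{fill}.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{main}]
  Only finitely many parameters are needed to define $D$, $v_1$, $P$,
  and a ruler on $\mu(s_0)$.  The given model $M'$ realizes their type,
  so we may assume that $M' \prec \Mm$ contains them.  Let $D' = D \cap
  M'$.  By Proposition~\ref{ratio-props}(\ref{r-onto}) and
  $\aleph_0$-saturation, $\st$ maps $D'$ onto $[0,1]$.  It maps
  $[v_1,v_2] \cap M'$ onto $[\lambda,1]$.  Let $C$ be the downward
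  closure in $M'$ of $\{u \in D' : \st(u) = 0\}$.

  For $u < w$ in $D'$, let $w \ominus u = b(s_0)$, where $b$ is the
  step through $(u,w)$.  Put $u \ominus u = s_0$.  This operation is
  definable, and Proposition~\ref{ratio-props}(\ref{r-add}) gives
  \[
  \st(w \ominus u) = \st(w) - \st(u).
  \]
  So for $u \le w$, we have $\st(u) = \st(w)$ iff $w \ominus u \in C$.
  Hence the fibers of $\st$ are the classes of an equivalence relation
  definable in $(M',C)$.  On the quotient $[0,1]$, the structure
  $(M',C)$ defines the order and the graph of addition.  By
  Proposition~\ref{product}, it also defines multiplication on $[0,1]
  \times [\lambda,1]$.

  Choose $n$ with $1/n \le 1-\lambda$.  The identity $\xi\eta = n(\xi -
  \xi(1-\eta/n))$ then defines multiplication on all of $[0,1]^2$.
  After scaling, every polynomial equation over $\Zz$ in variables from
  $[0,1]$ is definable.  Representing real numbers as quotients $(\xi -
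  \xi')/\eta$, with $\xi,\xi',\eta \in [0,1]$ and $\eta \ne 0$, we
  obtain an interpretation of $(\Rr,+,\cdot)$.
\end{proof}

\section{A counterexample} \label{sec:cx}
We now prove Theorem~\ref{cx}.  The structure will be a dense subset of
$(0,1)$, closed under solving equations in a generic analytic function
$F(x,y)$, and under nothing else.

\subsection{A generic function}
Let $F$ be real analytic near $[0,1]^2$.  For a multi-index $\alpha$,
let $F_\alpha$ be the corresponding partial derivative, restricted to
$[0,1]^2$ and extended by zero.  We write $F_x,F_y$ for the first
derivatives.  The structure
\[
\Rr_F = (\Rr,+,\cdot,<,(F_\alpha)_\alpha)
\]
is o-minimal and polynomially bounded \cite{vdd}, and it is model
complete \cite{gabrielov}.

Let $K \succeq \Rr_F$, with definable closure $\dcl_K$, and let
$\Omega$ be the $K$-vector space of K\"ahler differentials of $K/\Qq$.
Recall that for a tuple $z$ in $K$, the linear relations among the
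$dz_i$ are spanned by the gradients at $z$ of the polynomials over
$\Qq$ vanishing at $z$.  For $p = (p_1,p_2)$ in the closed unit square
of $K$, put
\[
\omega_{p,\alpha} = d(F_\alpha(p)) - F_{\alpha+(1,0)}(p)\,dp_1 -
F_{\alpha+(0,1)}(p)\,dp_2.
\]
Let $\Omega_0 \subseteq \Omega$ be the span of these forms.
\begin{lemma} \label{generic-F}
  We can choose $F$ so that $0 < F < 1$ on $[0,1]^2$, and the forms
  $\omega_{p,\alpha}$ are linearly independent in every $K \succeq
  \Rr_F$.
\end{lemma}
\begin{proof}
  Work in the Banach space of bounded holomorphic functions on the
  bidisc of radius $3$ which are real at real points.  Fix $n$ and $k$.
  For an $n$-tuple $\bar{p}$ of distinct points of $(-1,2)^2$, let
  $jF(\bar{p})$ be the tuple consisting of $\bar{p}$ and all
  derivatives of $F$ of order at most $k$ at those points.  Given
  finitely many polynomials over $\Qq$, let $\Sigma$ be the manifold of
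  their common zeros at which the gradients are independent.

  The condition that $jF$ be transverse to $\Sigma$, over given compact
  subsets of the domain and of $\Sigma$, is open in $F$.  It is also
  dense.  Indeed, polynomials $Q$ of bounded degree realize arbitrary
  $k$-jets at $n$ distinct points.  So $(\bar{p},Q) \mapsto
  j(F+Q)(\bar{p})$ is a submersion, and Sard's theorem applies.  By
  Baire's theorem, there is $F$ close to the constant $1/2$ which
  satisfies all these countably many transversality conditions.  At
  points of the closed unit square the conditions are first-order, so
  they hold in $K$.

  Now take distinct points $\bar{p}$ of the square in $K$, and let $z =
  jF(\bar{p})$.  Choose polynomials over $\Qq$ vanishing at $z$ whose
  gradients form a basis for the relations among the $dz_i$.  Let
  $\Sigma$ be the associated manifold.  A linear relation among the
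  $\omega_{p_i,\alpha}$ with $|\alpha| \le k$ gives a covector at $z$
  which is conormal to $\Sigma$.  By the definition of the forms, this
  covector also annihilates the image of the derivative of $jF$.  By
  transversality it is zero, so the relation is trivial.
\end{proof}
Fix such an $F$.  The next lemma is standard.  Its proof follows Jones
and Wilkie \cite{jw}; see also \cite[\S3]{nodiff}.
\begin{lemma} \label{dcl-diff}
  For $b \in K$ and $E \subseteq K$, we have $b \in \dcl_K(E)$ iff $db
  \in \Omega_0 + \operatorname{span}(dE)$.
\end{lemma}
\begin{proof}
  Suppose that $b \notin \dcl_K(E)$.  Extend $b$ and a basis of $E$ to
  a $\dcl_K$-basis of $K$.  Partial differentiation with respect to $b$
  defines a derivation of $K$ which obeys the chain rule for
  0-definable $C^1$ functions.  The induced functional on $\Omega$
  kills $\Omega_0$ and $dE$, but not $db$.

  Suppose that $b \in \dcl_K(E)$.  By model completeness, some
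  quantifier-free formula $\theta(\bx)$ over $E$ has a solution $\bc$
  and implies $x_1 = b$.  We may assume that the $F_\alpha$ are applied
  only to variables.  Let $\cA$ be the ring of germs at $\bc$ generated
  by $E$, the coordinates, and the functions $F_\alpha(\xi,\eta)$.
  Here each of $\xi,\eta$ is $0$, $1$, or a coordinate whose value at
  $\bc$ lies in $(0,1)$.  This ring is closed under differentiation.
  There are finitely many elements of $\cA$, vanishing at $\bc$, whose
  common zeros near $\bc$ satisfy $\theta$.

  Choose a longest list $h_1,\ldots,h_m \in \cA$ vanishing at $\bc$
  with independent gradients, and let $\Sigma$ be the manifold germ
  they define.  Cramer's rule gives vector fields with coefficients in
  $\cA$ which are tangent to $\Sigma$ and span its tangent space at
  $\bc$.  If $h \in \cA$ vanishes at $\bc$, then so do its derivatives
  along these fields, by maximality of $m$.  So $h$ is flat at $\bc$
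  along $\Sigma$.  Flat definable smooth germs are zero in polynomially
  bounded theories \cite{miller}, and hence $h$ vanishes on $\Sigma$.

  It follows that $x_1$ is constant on $\Sigma$.  Its gradient is
  therefore a linear combination of the $\nabla h_l(\bc)$.  For every
  $h \in \cA$,
  \[
  d(h(\bc)) \equiv \sum_i \partial_i h(\bc)\,dc_i \pmod{\Omega_0 +
    \operatorname{span}(dE)}.
  \]
  Applying this to the $h_l$ shows that $db = dc_1 \equiv 0$.
\end{proof}

\subsection{The structure}
A \emph{system over $E$} is a list of $n$ equations $F(\xi,\eta) =
\zeta$ in $n$ unknowns, where each of $\xi,\eta,\zeta$ is an unknown or
an element of $E$.  A solution in $(0,1)^n$ is \emph{regular} if the
Jacobian matrix is invertible there.  Regular solutions are isolated,
so their coordinates lie in $\dcl_K(E)$.

Let $H \subseteq (0,1)$ be countable, dense, and $\dcl$-independent in
$\Rr_F$.  Let $N_0 \subseteq (0,1)$ be the smallest set containing $H$
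and all coordinates of regular solutions of systems over $N_0$.  Let
$(K,N)$ be a monster model of the theory of $(\Rr_F,N_0)$.  Then $N$ is
dense in the unit interval of $K$, and closed under regular solutions.
In particular, it is closed under $F$.  Equip $N$ with the traces of
all 0-definable sets of $K$, and let $T_F$ be the resulting theory.

A \emph{triple} is a tuple $\tau = (a,b,c) \in N^3$ with $F(a,b) = c$.
Let $V$ be the $K$-vector space with a basis element $[x]$ for each $x
\in N$.  For $E \subseteq N$, let $V_E$ be the span of $\{[x] : x \in
E\}$.  To each triple, associate the vector
\[
\ell_\tau = [c] - F_x(a,b)[a] - F_y(a,b)[b],
\]
and let $L$ be the span of these vectors.  The linear map $d : V \to
\Omega$ given by $[x] \mapsto dx$ sends $\ell_\tau$ to
$\omega_{(a,b),0}$.  So the $\ell_\tau$ are linearly independent.
\begin{lemma} \label{no-extra}
  Suppose that $v \in V$ and $dv = \sum e_{p,\alpha}\omega_{p,\alpha}$.
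  Then $e_{p,\alpha} = 0$ unless $\alpha = 0$ and $p \in N^2$.
  Moreover, $v = \sum e_{p,0}\,\ell_{(p,F(p))}$.
\end{lemma}
\begin{proof}
  First consider the same statement for $(\Rr_F,N_0)$.  There $V = V_H
  + L$, by induction on the construction of $N_0$, using the
  invertibility of the Jacobians.  Write $v = v' + v''$ with $v' \in
  V_H$ and $v'' \in L$.  Then $dv' \in \Omega_0$, so $v' = 0$ by
  Lemma~\ref{dcl-diff} and the independence of $H$.  Thus $v \in L$,
  and Lemma~\ref{generic-F} lets us compare coefficients.

  Any equation in $\Omega$ is witnessed by the gradients of finitely
  many polynomials over $\Qq$.  Once these polynomials and the shapes
  of the sums are fixed, the statement is a first-order sentence about
  the pair.  So it transfers to $(K,N)$.
\end{proof}
\begin{corollary} \label{linear-model}
  \leavevmode
  \begin{enumerate}
  \item For $x \in N$ and $E \subseteq N$, we have $x \in \dcl_K(E)$
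    iff $[x] \in V_E + L$.
  \item The elements $F_\alpha(p)$, for $p \in N^2$ and $\alpha \ne 0$,
    are algebraically independent over $\Qq$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Part (1) combines Lemmas~\ref{dcl-diff} and \ref{no-extra}.  For (2),
  a linear relation $\sum e_{p,\alpha}\,d(F_\alpha(p)) = 0$ would put
  $\sum e_{p,\alpha}\omega_{p,\alpha}$ in $d(V)$.  So all its
  coefficients vanish, by Lemma~\ref{no-extra}.
\end{proof}
\begin{lemma} \label{hall}
  Let $E \subseteq N$.  Let $\Theta$ be a finite set of triples such
  that $(\ell_\tau)_{\tau \in \Theta}$ is a minimal linearly dependent
  family modulo $V_E$.  Let $P$ be the set of entries of these triples
  outside $E$.  Then $|P| = |\Theta| - 1$.
\end{lemma}
\begin{proof}
  Consider the $\Theta \times P$ matrix of coefficients.  Multiply each
  row by a new transcendental.  By Corollary~\ref{linear-model}(2), the
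  entry at $(\tau,x)$ is non-zero exactly when $x$ occurs in $\tau$,
  and the non-zero entries are algebraically independent.  Since the
  rows are dependent, they cannot be matched to distinct columns along
  non-zero entries.  By Hall's theorem, some set of rows is supported
  on fewer columns than its own size.  That set is dependent, so it is
  all of $\Theta$.  Thus $|P| < |\Theta|$.  The matrix has rank
  $|\Theta|-1$, so equality holds in $|P| \le |\Theta|-1$.
\end{proof}
Call $E \subseteq N$ \emph{closed} if $E = N \cap \dcl_K(E)$.
\begin{lemma} \label{closure}
  Let $E \subseteq N$.
  \begin{enumerate}
  \item If $x \in (N \cap \dcl_K(E)) \setminus E$, then $x$ is a
    coordinate of a regular solution of a system over $E$.
  \item If $E$ is closed, then $L \cap V_E$ is spanned by the
    $\ell_\tau$ with $\tau \in E^3$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Take a minimal set $\Theta$ of triples such that $[x] \in V_E +
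  \operatorname{span}\{\ell_\tau : \tau \in \Theta\}$.  These
  $\ell_\tau$ are independent modulo $V_E$, and the expression for
  $[x]$ uses all of them.  So they form a minimal dependent family
  modulo $V_{E \cup \{x\}}$.  By Lemma~\ref{hall}, the triples in
  $\Theta$ have exactly $|\Theta|$ distinct entries outside $E$,
  including $x$.  These entries form a solution of the system over $E$
  given by $\Theta$.  It is regular because the $\ell_\tau$ are
  independent modulo $V_E$.

  (2) Otherwise, there is a minimal dependent family $\Theta$ modulo
  $V_E$ consisting of triples not in $E^3$.  Then the set $P$ of
  Lemma~\ref{hall} is non-empty.  Deleting one triple from $\Theta$
  leaves a system over $E$ with regular solution $P$.  So $P \subseteq
  N \cap \dcl_K(E) = E$, which is absurd.
\end{proof}
\begin{proposition} \label{qe}
  $T_F$ has quantifier elimination and is weakly o-minimal.  Algebraic
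  closure in $N$ is given by $E \mapsto N \cap \dcl_K(E)$, so it has
  the exchange property.
\end{proposition}
\begin{proof}
  Let $\ba,\bb$ be finite tuples from $N$ with the same type in $K$,
  and let $x \in N$.  We seek $x' \in N$ such that $\ba x$ and $\bb x'$
  have the same type in $K$.  If $x \notin \dcl_K(\ba)$, the required
  type over $\bb$ is realized by a whole interval, which meets $N$ in
  an infinite set.  If $x \in \dcl_K(\ba)$, there is a unique candidate
  $x' \in K$.  By Lemma~\ref{closure}(1), it is an entry of $\bb$ or a
  coordinate of a regular solution of a system over $\bb$.  Hence $x'
  \in N$.

  Back-and-forth now gives quantifier elimination.  The remaining
  assertions follow from the o-minimality of $K$ and the density of
  $N$.
\end{proof}
\begin{proposition} \label{not-1b}
  $T_F$ is not topologically 1-based.
\end{proposition}
\begin{proof}
  Let $f(x,s,t) = F(F(x,t),s)$.  Take $(x,s,t) \in N^3$ generic, and
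  put $u = F(x,t)$ and $y = f(x,s,t)$.  The slope of the curve
  $f(-,s,t)$ at $x$ is $\sigma = F_x(u,s)F_x(x,t)$.  The Jacobian
  determinant of $(f,\sigma)$ with respect to $(s,t)$ is a polynomial
  in the first and second derivatives of $F$ at the distinct points
  $(x,t)$ and $(u,s)$.  This polynomial is non-zero, because the
  monomial $F_y(u,s)F_x(u,s)F_{xy}(x,t)$ occurs exactly once.  By
  Corollary~\ref{linear-model}(2), the determinant does not vanish, and
  neither does $\partial f/\partial s$.  So, with $x$ fixed,
  $(f,\sigma)$ is injective near $(s,t)$.

  Form monads in $N$ over a small, sufficiently saturated model
  containing $x,s,t$.  Take $t' \in \mu(t)$ with $t' \ne t$.  By
  Lemma~\ref{implicit}, there is $s' \in \mu(s)$ with $f(x,s',t') = y$.
  The curves with parameters $(s,t)$ and $(s',t')$ have different
  slopes at $x$.  As $N$ is dense, they differ at some point of
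  $\mu(x)$.  Thus $a = (x,y)$ and $b = (s,t)$ violate
  Definition~\ref{def-1b}.
\end{proof}

\subsection{There are no groups}
\begin{lemma} \label{surgical}
  Let $R \subseteq N \times Z$ be definable in $T_F^{\mathrm{eq}}$.
  Suppose that each $x \in N$ is related to at most $k$ elements of
  $Z$.  Then only finitely many $e \in Z$ have an infinite fiber $R^e
  \subseteq N$.
\end{lemma}
\begin{proof}
  Replace each fiber by its interior.  Write $x \sim x'$ if $x$ and
  $x'$ lie in the same fibers.  In any non-empty fiber, a point lying
  in as many fibers as possible has an infinite $\sim$-class.  Each
  class meets at most $k$ fibers.  So it suffices to show that $\sim$
  has finitely many infinite classes.

  By quantifier elimination, $\sim$ is the trace of a relation $S$
  definable in $K$.  Let $h(x)$ be the supremum of the interior of $S_x
  \cap (0,1)$.  Since $N$ is dense, $h$ is constant on each infinite
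  class, and takes different values on different infinite classes.  But
  a unary function definable in the o-minimal structure $K$ has only
  finitely many infinite fibers.
\end{proof}
The theory $T_F$ is geometric: it has exchange and eliminates
$\exists^\infty$.  By \cite[\S3]{gagelman}, the $\acl$-rank extends to
imaginaries via
\[
\rk(e/E) = \rk(a/E) - \rk(a/Ee),
\]
where $a$ is any real tuple with $e \in \dcl(Ea)$.  This rank is
additive and invariant under interalgebraicity, and types have
extensions of the same rank.
\begin{proposition} \label{no-groups}
  Every group $G$ interpretable in $N$ is finite.
\end{proposition}
\begin{proof}
  Work over a small model $E_0$ defining $G$, and let $m$ be the
  maximal rank of an element of $G$.  We first show that $m = 0$.  Take
  independent $g_1,g_2,g_3 \in G$ of rank $m$, and consider the four
  ``lines''
  \[
  \{g_1,g_2,g_1g_2\}, \quad \{g_2,g_3,g_2g_3\}, \quad
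  \{g_1g_2,g_3,g_1g_2g_3\}, \quad \{g_1,g_2g_3,g_1g_2g_3\}.
  \]
  By additivity and maximality, each of the six ``points''
  $e_1,\ldots,e_6$ appearing here has rank $m$.  Each line has rank
  $2m$ and is generated by any two of its points.  Any two lines share
  one point, and together have rank $3m$.

  We can replace the points by real tuples, as follows.  Choose real
  tuples $a_i$ with $e_i \in \dcl(E_0a_i)$, such that $a_i$ is
  independent from $g_1g_2g_3a_1 \cdots a_{i-1}$ over $E_0e_i$.  Let
  $c_i \subseteq a_i$ be a basis of $a_i$ over $E_0e_i$.  Then $c_1
  \cdots c_6$ is generic over $E_0g_1g_2g_3$.  Let $E$ be the closure
  of $E_0c_1 \cdots c_6$.  Over $E$, the ranks listed above are
  unchanged, and $e_i$ is interalgebraic with $a_i$.

  Let $C_1,\ldots,C_4 \subseteq N$ be the closures over $E$ of the real
  tuples on the four lines.  By submodularity, $C_{ij} = C_i \cap C_j$
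  has rank $m$ over $E$, so it is the closure of the common point.  Two
  points on a line are independent.  Therefore the intersection of any
  three of the $C_i$ is $E$.

  For closed $C \supseteq E$, let $\Lambda_C$ be the free vector space
  on the triples in $C^3 \setminus E^3$.  By Lemma~\ref{closure}(2),
  the map $\Lambda_C \to V_C/V_E$ given by $\tau \mapsto \ell_\tau$ is
  injective, with cokernel $(V_C+L)/(V_E+L)$.  By
  Corollary~\ref{linear-model}(1), this cokernel has dimension
  $\rk(C/E)$.

  Let $C_*$ be the union of the $C_i$, and let $\Lambda_* = \sum_i
  \Lambda_{C_i}$.  An element outside $E$ lies in at most two of the
  $C_i$, and the same goes for a triple outside $E^3$.  So the
  following diagram has exact rows:
  \[
  \begin{array}{ccccccccc}
    0 & \to & \bigoplus_{i<j} \Lambda_{C_{ij}} & \to & \bigoplus_i
    \Lambda_{C_i} & \to & \Lambda_* & \to & 0 \\[2pt]
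    & & \downarrow & & \downarrow & & \downarrow \\[2pt]
    0 & \to & \bigoplus_{i<j} V_{C_{ij}}/V_E & \to & \bigoplus_i
    V_{C_i}/V_E & \to & V_{C_*}/V_E & \to & 0.
  \end{array}
  \]
  The vertical maps are injective, as $E$ is closed.  By the snake
  lemma, the cokernel of the right-hand map has dimension $4 \cdot 2m -
  6m = 2m$.  But it surjects onto $(V_{C_*}+L)/(V_E+L)$, which has
  dimension $3m$.  Hence $m = 0$.

  Finally, let $g \in G$.  Take a real tuple $\ba$, generic over $E_0$,
  with $g \in \acl(E_0\ba)$.  Since $\rk(g/E_0) = 0$, the tuple $\ba$
  is still generic over $E_0g$.  Lemma~\ref{surgical} allows us to drop
  the coordinates of $\ba$ one at a time, so $g \in \acl(E_0)$.  Thus
  $G$ is small, hence finite.
\end{proof}
Propositions~\ref{qe}, \ref{not-1b}, and \ref{no-groups} together prove
Theorem~\ref{cx}.

\end{document}
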